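\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Sublinear-Query Community Detection and a Linear Lower Bound\\ for Max-Cut below the Goemans--Williamson Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many adjacency queries are needed to recognize a two-part structure in a sparse graph. In the stochastic block model with two communities, average degree $d$ and bias $\lambda$, the communities can be detected from the whole graph exactly when $d\lambda^2>1$. We show that sublinear algorithms have their own threshold, $d\lambda^4=1$. Above it the query complexity is $n^{\kappa+o(1)}$, where $\kappa=\frac{\ln d}{2\ln(d\lambda^2)}<1$, and this is attained by counting collisions. Below it every adaptive algorithm needs $\Omega(n)$ queries.

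The lower bound extends to hypergraphs. It implies that approximating the Max-Cut value of a bounded-degree graph within a factor $0.87$ requires $\Omega(n)$ queries. Hence no sublinear-query algorithm matches the Goemans--Williamson ratio $0.878\ldots$, however much computation it uses. A linear lower bound was previously known for ratios above $16/17$.
\end{abstract}

%=====================================================================
\section{Introduction}

Many questions about a network ask whether its vertices fall into two groups, with unusually few or unusually many edges between them. The first case is the basic form of graph clustering, and the second is Max-Cut. When the whole graph can be read, eigenvectors and semidefinite programming are the standard tools for both. It is natural to ask how much of their power survives when only a vanishing fraction of the graph can be read.

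We work in the \emph{bounded-degree model} of Goldreich and Ron \cite{GR02}. The vertex set is $[n]$, and a query $(v,i)$ returns the $i$th neighbor of $v$, if there is one. Spectral information is accessible in this model through random walks. Czumaj, Peng and Sohler \cite{CPS15} recognize cluster structure by counting collisions between walks from sampled vertices. Their key observation is that these counts measure the contribution of the few slowly decaying eigenvectors, even though the clusters are unknown. The same approach gives Max-Cut algorithms for expanders and clusterable graphs \cite{PY23,JK24}.

Let $\val(G)$ be the largest fraction of the edges of $G$ that cross a bipartition. The algorithm of Goemans and Williamson \cite{GW95} approximates $\val(G)$ within $0.87856\ldots$ in polynomial time. Fei and Rubinfeld \cite{FR26} analyzed the random-walk test for bipartiteness through the Goemans--Williamson relaxation, and they asked whether this connection leads to sublinear tolerant testers for general graphs. Fei \cite{Fei25}, extending a question of Bogdanov, Obata and Trevisan \cite{BOT02}, asked for the query complexity of all gap versions of constraint satisfaction problems. A central case of these questions is the following.
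\begin{quote}
\emph{Can the Goemans--Williamson ratio be attained with $o(n)$ queries?}
\end{quote}
We show that it cannot. The proof determines how far collision counting can go on random planted instances, and shows that no other method goes further.

%=====================================================================
\subsection{Our results}

Our first result concerns Max-Cut. The promise on the number of edges excludes the trivial hard case of an almost empty graph. Algorithms may be randomized and adaptive, and must succeed with probability $\frac23$.

\begin{theorem}\label{thm:maxcut}
For each of the following problems there is a constant $\Delta$ such that the problem requires $\Omega(n)$ queries on $n$-vertex graphs with maximum degree at most $\Delta$ and at least $n$ edges.
\begin{enumerate}
\item[(a)] Distinguishing $\val(G)\ge 0.6666$ from $\val(G)\le 0.5799$. In particular, approximating $\val(G)$ within a factor $0.87$ requires $\Omega(n)$ queries.
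\item[(b)] For any fixed $0<\varepsilon<\frac14$, distinguishing $\val(G)\ge\frac12+\varepsilon$ from $\val(G)\le\frac12+4\varepsilon^2$.
\end{enumerate}
\end{theorem}

Problem (a) is solved in polynomial time by \cite{GW95}. In (b) the separation is wider. Given a graph of value $\frac12+\varepsilon$, the algorithm of Charikar and Wirth \cite{CW04} finds a cut of value $\frac12+\Omega(\varepsilon/\log(1/\varepsilon))$.

Our second result concerns the standard random model of cluster structure.

\begin{definition}\label{def:sbm}
Fix $d>1$ and $0<|\lambda|<1$. In the \emph{planted model}, $x\in\{\pm1\}^n$ is uniform and each pair $uv$ is independently an edge with probability $\frac dn(1+\lambda x_ux_v)$. In the \emph{null model} each pair is independently an edge with probability $\frac dn$. A \emph{detection algorithm} decides which model generated the graph, with error at most $\frac13$ under each. It uses \emph{vertex queries}, which return all neighbors of a vertex.
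\end{definition}

\begin{theorem}\label{thm:sbm}
Fix $d>1$ and $0<|\lambda|<1$.
\begin{enumerate}
\item[(a)] If $d\lambda^4<1$, then detection requires $\Omega(n)$ queries.
\item[(b)] If $d\lambda^4\ge1$, then detection requires $n^{\kappa-o(1)}$ queries, where $\kappa=\frac{\ln d}{2\ln(d\lambda^2)}$.
\item[(c)] If $d\lambda^4>1$, then $\kappa<1$ and $O(n^\kappa)$ queries suffice.
\end{enumerate}
\end{theorem}

%=====================================================================
\subsection{Comparison with earlier bounds and with the Kesten--Stigum threshold}

To our knowledge, the strongest linear lower bound for Max-Cut so far is that of \cite{BOT02}. It applies to ratios above $16/17\approx0.941$ and is obtained by a reduction from linear equations. For smaller ratios the known bounds have the form $n^{1/2+c}$, with a small constant $c$ \cite{Yos11,CKKMP18}. Chiplunkar et al.\ \cite{CKKMP18} proved their bound on random graphs with noisy edge parities, which are close relatives of the block model. They showed that the exponent exceeds $\frac12$ by an amount proportional to the noise. For the block model, Theorem \ref{thm:sbm} gives the exact exponent and shows that it reaches $1$ while the problem is still easy in polynomial time.

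Indeed, with the whole graph available, the two models can be told apart with vanishing error precisely above the Kesten--Stigum threshold $d\lambda^2=1$ \cite{DKMZ11,MNS15}. So in the range $d^{-1}<\lambda^2<d^{-1/2}$ the query complexity of detection is $\Theta(n)$.

%=====================================================================
\subsection{Our techniques}

We start from the collision statistic of \cite{CPS15}, with breadth-first layers in place of walk distributions. The $h$th layer around a vertex has about $d^h$ vertices, and its labels sum to about $\pm(d\lambda)^h$. The number of edges inside the layer has standard deviation about $d^h/\sqrt n$. The hidden community vector shifts its mean by about $(d\lambda)^{2h}/n$. The shift is visible once $(d\lambda^2)^h\gg\sqrt n$, and this happens with $d^h\ll n$ exactly when $d\lambda^4>1$.

The lower bound shows that collisions carry all the available information, and that no strategy collects them much more efficiently. An algorithm with $\delta n$ queries can see linearly many cycles. The likelihood ratio is a signed sum over these cycles, and it stays bounded only because of cancellation. The algorithm may try to defeat the cancellation by choosing where to explore after it has seen the collisions. We handle this in two steps.

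\begin{itemize}
\item We prove a moment inequality that holds under every adaptive strategy (Lemma \ref{lem:moment}). It compares the squared likelihood ratio with a \emph{positive} sum over explored subgraphs. In that sum an edge of the exploration forest has weight barely above $\lambda^2$, and a collision has a large constant weight. The proof uses a high moment to turn this small slack into a supermartingale.
\item We bound the positive sum by counting explored paths (Lemma \ref{lem:paths}). Few paths contain many collisions. Each remaining path can be traversed in a direction in which at most half of its steps lead away from a root, and only those steps offer about $d$ choices. Thus the number of paths of length $\ell$ grows like $d^{\ell/2}$, which leads to the condition $\lambda^2\sqrt d<1$.
\end{itemize}

For Theorem \ref{thm:maxcut}(a) we plant copies of $K_4$ that are split evenly by a hidden cut. A first-moment bound on the null model then suffices to go below $0.878$.

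%=====================================================================
\subsection{Other related work}

Collision-based graph testing goes back to Goldreich and Ron \cite{GR00}. Tolerant testing of bipartiteness and unique games is studied in \cite{Yos26}, and multi-pass streaming lower bounds for Max-Cut are proved in \cite{FMW25}.

Several of our ingredients have close precedents. Expanding the likelihood ratio over cycles is standard for block models \cite{MNS15}. For a fixed observation graph, information percolation \cite{AB20,PW20} bounds correlations using the weight $\lambda^2$ per edge; Lemma \ref{lem:moment} plays that role for adaptive observations. Its proof uses Bonami's two-point inequality \cite{Bon70} and symmetrization, in the spirit of self-normalized martingale inequalities \cite{BT08}. The square-root growth of paths in small subgraphs is known for near-Ramanujan graphs \cite{Kah95,HMMP24}. We need a version with irregular degrees and heavily weighted collisions, and we prove it directly.

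%=====================================================================
\subsection{Organization of the paper}

Section \ref{sec:pre} introduces the hypergraph model and the exploration process. Section \ref{sec:alg} presents the detection algorithm. Section \ref{sec:analysis} states four key lemmas and derives both theorems from them. The lemmas are proved in Section \ref{sec:proofs}, and Section \ref{sec:conclusion} concludes. The Appendix contains two auxiliary tools.

%=====================================================================
\section{Preliminaries}\label{sec:pre}

Throughout, $n$ is sufficiently large in terms of all constants, and we ignore rounding. For $x\in\{\pm1\}^n$ let $x_S=\prod_{v\in S}x_v$. For a function $F$ on $\{\pm1\}^n$ let $\widehat F(S)=\E_x[F(x)x_S]$. We write $F\preceq F'$ if $0\le\widehat F(S)\le\widehat{F'}(S)$ for all $S$. This order is preserved by sums, products and exponentials, and $1+F\preceq e^F$ whenever $0\preceq F$. If $\Sigma$ is a sum of $a$ independent uniform signs, then
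\begin{equation}\label{eq:subg}
\E\exp(t\Sigma^2/a)\le(1-2t)^{-1/2}\qquad(0\le t<\tfrac12).
\end{equation}

\paragraph{The hypergraph model.}
For a set $e$, let $\T(e)$ be the family of its nonempty subsets of even size. Fix $r\ge2$, $d>0$ and a function $\psi:\{\pm1\}^r\to[0,\infty)$ of mean $1$. Assume that $\psi$ is invariant under permuting the coordinates and under negating all of them. Then
\[
\psi(x)=1+\sum_{T\in\T([r])}\psi_{|T|}\,x_T,\qquad |\psi_j|\le1,\qquad \psi\le 2^r .
\]
We set
\[
\lambda=\psi_2,\qquad k=(r-1)d,\qquad p=(r-1)!\,d/n^{r-1},
\]
and we assume $|\lambda|<1$. In the null model $\Qq$, each $r$-subset of $[n]$ is independently an edge with probability $p$. In the planted model $\Pp$, the vector $x$ is uniform and each $r$-set $e$ is independently an edge with probability $p\,\psi(x_e)$, where $x_e$ denotes the restriction of $x$ to $e$. Definition \ref{def:sbm} is the case $r=2$. A vertex query returns all edges containing the vertex. The \emph{advantage} of an algorithm is the absolute difference between its acceptance probabilities under $\Pp$ and $\Qq$.

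\paragraph{The exploration.}
For lower bounds we may fix a deterministic algorithm. Give every $r$-set an independent uniform \emph{stamp} in $[0,1]$. We maintain a set $V$ of \emph{discovered} vertices, initially empty, and break a query at $u$ into steps. First we add $u$ to $V$, if it is not there. Then we \emph{expose} the unexposed $r$-sets containing $u$, one per step, in order of their stamps. Exposing a set reveals whether it is an edge, and if it is, its vertices are added to $V$. We fix a cap $N=\delta n\le n/2$ and halt as soon as $|V|>N-r$. Thus $|V|\le N$ always. We write $V_t$ for the set $V$ after $t$ steps.

A set $e$ exposed during the query at $u$ is \emph{fresh} if $e\cap V=\{u\}$ just before its exposure. A fresh set that is an edge is a \emph{tree edge}; its other vertices are \emph{children} of $u$, and $u$ is their \emph{parent}. Every other exposed edge is a \emph{collision}. The vertex--edge incidence graph of the tree edges is a forest.

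A \emph{path} of length $\ell\ge1$ is a sequence $v_0,e_1,v_1,\dots,e_\ell,v_\ell$ of distinct vertices and distinct edges with $v_{i-1},v_i\in e_i$, taken up to reversal. \emph{Cycles} are defined likewise, with $\ell\ge2$ and $v_0=v_\ell$. A path or cycle is \emph{explored} if all its edges are exposed by the end of the exploration.

%=====================================================================
\section{The algorithm}\label{sec:alg}

Let $r=2$ and $d\lambda^4>1$. The algorithm has a large constant integer parameter $A$. Let $\pi_A$ be the probability that a Poisson variable of mean $d$ is at least $A$. Put $R=\lceil A/\pi_A\rceil$ and $V'=\{R+1,\dots,n\}$. Let $h$ be the least integer with $(d\lambda^2)^h\ge A\sqrt n$.

\begin{center}
\begin{tabular}{|p{0.9\textwidth}|}
\hline
\textbf{Collision-Test}$(G,A)$\\
\hline
\begin{enumerate}
\item Query the vertices $1,\dots,R$, and take the first one with at least $A$ neighbors in $V'$. Let $S_0$ consist of its $A$ smallest neighbors in $V'$. If there is no such vertex, output \emph{null}.
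\item Compute the breadth-first layers $S_1,\dots,S_h$ from $S_0$ in $G[V']$. If $|S_i|>A^{3/2}d^i$ for some $i$, stop and output \emph{null}.
\item Query the vertices of $S_h$, and let $X=e(S_h)-\frac dn\binom{|S_h|}2$, where $e(S_h)$ is the number of edges inside $S_h$.
\item Output \emph{planted} if $|X|>A|S_h|/\sqrt n$, and \emph{null} otherwise.
\end{enumerate}\\
\hline
\end{tabular}
\end{center}

The first step only serves to find a starting set whose labels are noticeably biased.

%=====================================================================
\section{Analysis}\label{sec:analysis}

\subsection{Key properties}

The proofs of the lemmas in this subsection appear in Section \ref{sec:proofs}. The first lemma says that the bias of the starting set persists. Let $M_i=\sum_{v\in S_i}x_v$.

\begin{lemma}\label{lem:bias}
Let $r=2$ and $d\lambda^4>1$, and let $A$ be a large enough constant. Under $\Pp$, with probability at least $0.9$, \textbf{Collision-Test} reaches Step 3 and $|M_h|\ge\frac14|\lambda|A(d|\lambda|)^h$.
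\end{lemma}

The other lemmas concern an arbitrary exploration under $\Qq$. For an exposed set $e$, let $\xi_e=1$ if $e$ is an edge and $\xi_e=-p/(1-p)$ otherwise. Then $\xi_e$ has mean zero given the history before its exposure. Define
\[
Z_t(S)=\E_x\Big[x_S\prod_{e\text{ exposed by step }t}\big(1+\xi_e(\psi(x_e)-1)\big)\Big],\qquad L_t=Z_t(\emptyset).
\]
For fixed $x$, each factor is the ratio of the planted and null probabilities of the observed outcome. Hence $L_t$ is the likelihood ratio of the first $t$ steps. It is a $\Qq$-martingale, and $L_{t+1}\le2^rL_t$.

We compare $Z_t(S)^2$ with a positive counterpart. Given $\lambda^2<\theta<1$ and $\Lambda\ge1$, define for every exposed $e$ and every $T\in\T(e)$
\[
w_t(e,T)=\begin{cases}
\theta&\text{if $e$ is a tree edge and $|T|=2$,}\\
\Lambda&\text{if $e$ is a tree edge and $|T|\ge4$, or $e$ is a collision,}\\
p\,\Lambda^{1+|T\cap V_t|}&\text{if $e$ is not an edge,}
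\end{cases}
\]
and let
\[
K_t(S)=\E_x\Big[x_S\prod_{e\text{ exposed by step }t}\Big(1+\sum_{T\in\T(e)}w_t(e,T)x_T\Big)\Big].
\]
Thus $K_t(S)$ is a sum over \emph{selections}. A selection chooses one $T_e\in\T(e)$ for some of the exposed sets $e$, so that the symmetric difference of the chosen sets is $S$. It contributes $\prod w_t(e,T_e)$. In particular $K_t(S)$ is nondecreasing in $t$, $K_t(\emptyset)\ge1$, and $K_t(S)=0$ implies $Z_t(S)=0$. Let $K$ be the final value of $K_t(\emptyset)$.

\begin{lemma}\label{lem:moment}
Let $\lambda^2<\theta<1$. For every sufficiently large integer $s$ there is a constant $\Lambda$ such that, for every exploration and every stopping time $\tau$,
\[
\E_\Qq\big[L_\tau^{2s}/K_\tau(\emptyset)^{s-1}\big]\le2 .
\]
\end{lemma}

The next lemma reduces the control of $K$ to a count of paths. Given $B\ge1$, a path or cycle of length $\ell$ with $j$ collisions has \emph{weight} $\theta^{\ell-j}B^j$. Let $W$ be the total weight of the explored paths.

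\begin{lemma}\label{lem:K}
For all $\theta,\Lambda$ and $\varepsilon>0$ there are constants $B\ge1$ and $\sigma>0$ with the following property. If $\delta\le\sigma$ and $\Qq[W>\sigma n]\le\varepsilon$, then $\Qq[K>1+\varepsilon]\le3\varepsilon$.
\end{lemma}

\begin{lemma}\label{lem:paths}
Let $0<\theta<1$ and $B\ge1$ be constants. The following bounds hold uniformly over all explorations.
\begin{enumerate}
\item[(a)] If $k\theta^2<1$, then $\E_\Qq W\le C\sqrt\delta\,n$ for all sufficiently small constants $\delta$, where $C$ does not depend on $\delta$.
\item[(b)] Let $r=2$ and $d\theta^2>1$. If $N=n^a$, where $0<a<1$ and $2a\log_d(d\theta)<1$, then $W=o(n)$ with $\Qq$-probability $1-o(1)$.
\end{enumerate}
\end{lemma}

%=====================================================================
\subsection{Proof of Theorem \ref{thm:sbm}}

\subsubsection{The upper bound}

Given the labels and the layers $S_0,\dots,S_h$, the pairs inside $S_h$ are edges independently, with their original probabilities. So in both models the conditional variance of $X$ is at most $d|S_h|^2/n$.

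Under $\Qq$ the conditional mean of $X$ is zero. By Chebyshev's inequality the algorithm errs with probability at most $d/A^2$.

Under $\Pp$ the conditional mean is $\frac{d\lambda}{2n}(M_h^2-|S_h|)$. On the event of Lemma \ref{lem:bias},
\[
M_h^2\ \ge\ \tfrac1{16}\lambda^2A^2d^h(d\lambda^2)^h\ \ge\ \tfrac1{16}\lambda^2A^{3/2}|S_h|\sqrt n .
\]
For large $A$ the mean therefore exceeds $2A|S_h|/\sqrt n$ in absolute value. The error probability is at most $0.1+d/A^2$.

The number of queries is $O(d^h)=O(n^\kappa)$. Finally, $\kappa<1$ is equivalent to $d<(d\lambda^2)^2$, that is, to $d\lambda^4>1$. This proves part (c).

\subsubsection{The lower bounds}

Parts (a) and (b) follow from the next proposition.

\begin{proposition}\label{prop:lower}
\begin{enumerate}
\item[(a)] If $k\lambda^4<1$, then for every $\varepsilon'>0$ there is $c>0$ such that every algorithm with at most $cn$ vertex queries has advantage at most $\varepsilon'$.
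\item[(b)] If $r=2$, $d\lambda^4\ge1$ and $a'<\kappa$, then every algorithm with at most $n^{a'}$ vertex queries has advantage $o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), choose $\theta\in(\lambda^2,1)$ with $k\theta^2<1$. In case (b), choose $a\in(\max\{a',0\},\kappa)$, and then $\theta\in(\lambda^2,1)$ with $2a\log_d(d\theta)<1$. This is possible because $2\kappa\log_d(d\lambda^2)=1$.

Let $\varepsilon>0$ be small. Take $s$ large, with $2^{1/s}\le1+\varepsilon$. Take $\Lambda$ from Lemma \ref{lem:moment}, and then $B$ and $\sigma$ from Lemma \ref{lem:K}. Let the cap $N$ be $\delta n$ for a small constant $\delta$ in case (a), and $n^a$ in case (b). Lemma \ref{lem:paths} gives $\Qq[W>\sigma n]\le\varepsilon$, so $\Qq[K>1+\varepsilon]\le3\varepsilon$.

Let $\tau$ be the first step with $|L_t-1|>\varepsilon^{1/3}$, or the last step if there is none. Then $\E_\Qq L_\tau=1$ and $L_\tau\le2^{r+1}$. Since $K\ge K_\tau(\emptyset)\ge1$, Lemma \ref{lem:moment} and Jensen's inequality give $\E_\Qq[L_\tau^2/K]\le2^{1/s}$. Splitting according to whether $K\le1+\varepsilon$, we get
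\[
\E_\Qq L_\tau^2\le(1+\varepsilon)^2+3\varepsilon\cdot4^{r+1}=1+O(\varepsilon).
\]
By Chebyshev's inequality, $L_t$ ever leaves $[1-\varepsilon^{1/3},1+\varepsilon^{1/3}]$ with probability $O(\varepsilon^{1/3})$. The total variation distance between the two laws of the exploration is $\E_\Qq(1-L_{\rm final})_+$, so it is $O(\varepsilon^{1/3})$.

It remains to account for the cap. Under $\Qq$, an algorithm with $q$ queries discovers at most $(1+k)q$ vertices in expectation. If $q\le\varepsilon N/(2+2k)$, it is halted with probability at most $\varepsilon$ under $\Qq$, and hence with probability $O(\varepsilon^{1/3})$ under $\Pp$. Its advantage is thus $O(\varepsilon^{1/3})$, where the implied constant depends only on $r$.
\end{proof}

%=====================================================================
\subsection{Proof of Theorem \ref{thm:maxcut}}

Replace each edge of the hypergraph by a clique, obtaining a multigraph $G^*$. In both models the number $m$ of hyperedges is $(1+o(1))dn/r$ with probability $1-o(1)$. Under $\Qq$, given $m$, the hyperedges are sampled uniformly without replacement. By Hoeffding's comparison theorem \cite[Theorem 4]{Hoe63}, moment generating functions of sums over the hyperedges are at most those for sampling with replacement.

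\paragraph{The instance for part (a).}
Let $r=4$ and $d=26.9$, and let
\[
\psi(x)=\tfrac83\cdot\mathbf 1[x_1+x_2+x_3+x_4=0]=1-\tfrac13\sum_{i<j}x_ix_j+x_1x_2x_3x_4 .
\]
Then $k\lambda^4=80.7/81<1$. Under $\Pp$, the vector $x$ cuts four of the six edges of every clique, so $\val(G^*)\ge\frac23$.

Now consider $\Qq$. Fix a bipartition with parts of sizes $\alpha n$ and $(1-\alpha)n$, and put $t=\alpha(1-\alpha)\le\frac14$. Let $\varphi$ be the number of cut edges in a random $4$-clique. Up to $O(1/n)$, we have $\varphi=4$ with probability $6t^2$ and $\varphi=3$ with probability $4t(1-2t)$; otherwise $\varphi=0$. Both expressions increase on $[0,\frac14]$. Therefore
\[
\E(5/3)^\varphi\le\frac{6(5/3)^4+8(5/3)^3+2}{16}+O(1/n)=\frac{16}3+O(1/n).
\]
Given $m$, some bipartition cuts at least $3.479m$ edges with probability at most
\[
2^n\big(16/3+O(1/n)\big)^m(5/3)^{-3.479m}.
\]
This tends to zero, because $m/n\to6.725$ and
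\[
\frac{\ln2}{6.725}+\ln\frac{16}3<1.77705<1.77716<3.479\ln\frac53 .
\]
Hence $\val(G^*)\le3.479/6<0.57984$ with probability $1-o(1)$.

\paragraph{The instance for part (b).}
Let $r=2$, $\lambda=-2.02\varepsilon$ and $d=0.99\lambda^{-4}>15$. Under $\Pp$, the vector $x$ cuts a $\frac12+1.01\varepsilon-o(1)$ fraction of the edges with probability $1-o(1)$. Under $\Qq$, a fixed bipartition cuts a random pair with probability at most $\frac12+O(1/n)$. Hoeffding's inequality and a union bound give
\[
\val(G^*)\le\tfrac12+\sqrt{(\ln2)/d}+o(1)<\tfrac12+3.5\varepsilon^2
\]
with probability $1-o(1)$.

\paragraph{Bounding the degree.}
Discard the hyperedges that contain a vertex of degree greater than a constant $\Delta_0$. Form the cliques and merge parallel edges. The result is a simple graph $G$ of maximum degree at most $\Delta=(r-1)\Delta_0$.

In both models each vertex degree is dominated by a binomial variable of mean at most $2^rd$. So the expected number of discarded hyperedges is at most $\eta n$, where $\eta\to0$ as $\Delta_0\to\infty$. The expected number of pairs of hyperedges that share two vertices is $O(1)$. Hence, for large $\Delta_0$, with probability at least $0.98$ the graph $G$ has at least $n$ edges and satisfies the required bound on $\val(G)$.

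A query to $G$ at $v$ is answered with at most $1+\Delta$ vertex queries. We query $v$, and if its degree is at most $\Delta_0$ we also query its neighbors. An algorithm for the gap problem with $q$ queries therefore gives advantage at least $0.29$ with $(1+\Delta)q$ vertex queries. Proposition \ref{prop:lower}(a) yields $q=\Omega(n)$. The statement about approximation follows from $0.5799<0.87\cdot0.6666$. \qed

%=====================================================================
\section{Proofs of central properties (Lemmas \ref{lem:bias}--\ref{lem:paths})}\label{sec:proofs}

\subsection{Persistence of the bias: Proof of Lemma \ref{lem:bias}}

Every failure probability below tends to zero when first $n\to\infty$ and then $A\to\infty$.

Fix $u\le R$. Given the neighbors of $u$ in $V'$, the products $x_ux_v$ over these neighbors are independent with mean $\lambda$. So the probability that $u$ has at least $A$ such neighbors, and the labels of the first $A$ have sum less than $|\lambda|A/2$ in absolute value, is at most $(\pi_A+o(1))e^{-\lambda^2A/8}$. Summing over $u$ gives at most $(A+1)e^{-\lambda^2A/8}+o(1)$.

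With probability at least $1-A^{-2}$ we have $|\sum_vx_v|\le A\sqrt n$. Given such an $x$, the $R$ degrees into $V'$ are independent and asymptotically Poisson with mean $d$. Thus Step 1 fails with probability at most $e^{-A}+o(1)$. From now on we condition on such an $x$ and on $S_0$, with $|\lambda|A/2\le|M_0|\le A$.

Given the first $i$ layers, the mean of $|S_{i+1}|$ is at most $d(1+A/\sqrt n)|S_i|$. Since $h=O(\log n)$, the maximal inequality for nonnegative supermartingales shows that Step 2 stops with probability at most $(1+o(1))A^{-1/2}$.

Suppose it has not stopped by layer $i$. Let $n_+$ and $n_-$ count the vertices of $V'$ with each label that lie in no layer so far. Each of them joins $S_{i+1}$ independently, with probability
\[
\rho_\pm=1-\prod_{w\in S_i}\Big(1-\frac dn(1\pm\lambda x_w)\Big)\le\frac{2d|S_i|}n .
\]
Put $\mu=d\lambda$. Taking logarithms of the products and using the mean value theorem gives $\rho_+-\rho_-=\frac{2\mu M_i}n(1+O(|S_i|/n))$. Also $n_++n_-=n-O_A(d^i)$ and $|n_+-n_-|\le A\sqrt n+R+\sum_{j\le i}|M_j|$. So the conditional mean of $M_{i+1}$ is
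\[
\frac{n_++n_-}2(\rho_+-\rho_-)+\frac{n_+-n_-}2(\rho_++\rho_-)
=\mu M_i+O_A\Big(\frac{d^i}n\Big(\sqrt n+\sum_{j\le i}|M_j|\Big)\Big).
\]
The conditional variance is at most $2dA^{3/2}d^i$. Fix $\nu$ with $\sqrt d<\nu<|\mu|$. By Chebyshev's inequality, except with total probability $O(A^{-0.3})$, every $M_{i+1}$ lies within $A^{0.9}\nu^i$ of its conditional mean. On that event, as long as $|M_j|\le2A|\mu|^j$ for all $j\le i$,
\[
\Big|\frac{M_{i+1}}{\mu^{i+1}}-\frac{M_i}{\mu^i}\Big|\le A^{0.9}\Big(\frac{\nu}{|\mu|}\Big)^i+O_A\Big(\frac{|\lambda|^{-i}}{\sqrt n}+\frac{d^i}n\Big).
\]
We have $d^h=o(n)$ and $|\lambda|^{-h}\le d^{h/4}\le n^{1/4}$, so the right-hand sides sum to $O(A^{0.9})+o(1)$. By induction, $|M_i/\mu^i-M_0|\le|\lambda|A/4$ for all $i\le h$. \qed

%=====================================================================
\subsection{An adaptive moment inequality: Proof of Lemma \ref{lem:moment}}

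Let $f(a,b)=a^{2s}/b^{s-1}$, with $f(0,0)=0$, and put $Y_t(S)=f(Z_t(S),K_t(S))$. The function $f$ is nonincreasing in $b$. Its other properties are collected in Fact \ref{fact:f}. A step that only adds a queried vertex to $V$ cannot increase $Y_t(S)$. For exposures we prove the following.

\begin{claim}\label{clm:step}
Fix $0<\alpha<1$. If $s$ is large enough, and $\Lambda$ is large enough in terms of $s$, then for every $S$ and every step that exposes a set $e$,
\[
\E_\Qq[Y_{t+1}(S)\mid\text{history}]\le Y_t(S)+\alpha p\sum_{T\in\T(e)}Y_t(S\sd T).
\]
\end{claim}

\begin{proof}
Let $u$ be the queried vertex, and put $e'=e\setminus\{u\}$ and $\xi=\xi_e$. Write
\[
a=Z_t(S),\quad b=K_t(S),\quad a'=\sum_{T\in\T(e)}\psi_{|T|}Z_t(S\sd T),\quad b'=\sum_{T\in\T(e)}K_t(S\sd T).
\]
Then $Z_{t+1}(S)=a+\xi a'$. Fact \ref{fact:f}(i) gives
\begin{equation}\label{eq:ab}
f(a',b')\le2^{rs}\sum_{T\in\T(e)}Y_t(S\sd T).
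\end{equation}
If $e$ is not an edge, then $K_{t+1}(S)\ge b+\Lambda pb'$. If $e$ is a collision, then $K_{t+1}(S)\ge b+\Lambda b'$.

Suppose that $e$ is a tree edge. No earlier exposed edge meets $e'$. So if $S'$ meets $e'$, every selection counted in $K_t(S')$ uses a non-edge whose chosen subset meets $e'$. The weight of that choice grows by a factor of at least $\Lambda$ when $e'$ is discovered. With the convention $w_{t+1}(e,\emptyset)=1$, this gives
\begin{equation}\label{eq:tree}
K_{t+1}(S)\ge\sum_{T\in\T(e)\cup\{\emptyset\}}w_{t+1}(e,T)\,\Lambda^{\mathbf 1[(S\sd T)\cap e'\ne\emptyset]}\,K_t(S\sd T).
\end{equation}
We distinguish two cases, both determined before $e$ is exposed.

\emph{Case 1: $e$ is not fresh, or $S\cap e'=\emptyset$.}
Every $T\in\T(e)$ meets $e'$. Hence, whenever $e$ is an edge, $K_{t+1}(S)\ge b+\theta\Lambda b'$. We have $\E\xi^2\le2p$. Moreover $\xi^2+\E\xi^2$ is at most $3$ for an edge and at most $3p$ for a non-edge. So in either outcome
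\[
K_{t+1}(S)\ge b+\tfrac13\theta\Lambda\,(\xi^2+\E\xi^2)\,b' .
\]
By Fact \ref{fact:f}(ii), the conditional mean of $Y_{t+1}(S)$ is at most
\[
f(a,b)+4p\,(2s)^s\Big(\frac6{\theta\Lambda}\Big)^{s-1}f(a',b').
\]
The claim follows from \eqref{eq:ab} when $\Lambda$ is large.

\emph{Case 2: $e$ is fresh and $S\cap e'\ne\emptyset$.}
There is exactly one even subset $T_0$ of $e$ with $T_0\cap e'=S\cap e'$, and it is nonempty. For every other even $T\subseteq e$, including $\emptyset$, the set $S\sd T$ meets $e'$. Fix $\eta>0$ with $\lambda^2<(1-\eta)\theta$.

If $e$ is an edge, then $Z_{t+1}(S)=\sum_T\psi_{|T|}Z_t(S\sd T)$, where $T$ ranges over all even subsets of $e$ and $\psi_0=1$. Apply \eqref{eq:tree} and Fact \ref{fact:f}(i), with share $1-\eta$ for $T_0$ and share $\eta2^{-r}$ for each other $T$. We get
\[
Y_{t+1}(S)\le\frac{\psi_{|T_0|}^{2s}}{(1-\eta)^s\,w_{t+1}(e,T_0)^{s-1}}\,Y_t(S\sd T_0)+\frac{(2^r/\eta)^s}{(\theta\Lambda)^{s-1}}\sum_{T\ne T_0}Y_t(S\sd T).
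\]
If $|T_0|=2$, the first coefficient equals $\theta\big(\lambda^2/((1-\eta)\theta)\big)^s$, which is at most $\alpha/2$ for large $s$. The coefficient for $|T_0|\ge4$ and the second coefficient are at most $\alpha/2$ for large $\Lambda$.

If $e$ is not an edge, then $|\xi|\le2p$. Apply Fact \ref{fact:f}(i) with shares $1-\frac p{4s}$ and $\frac p{4s}$. For large $\Lambda$,
\[
Y_{t+1}(S)\le\Big(1+\frac p2\Big)f(a,b)+p\,\frac{(16s)^s}{\Lambda^{s-1}}f(a',b')
\le\Big(1+\frac p2\Big)Y_t(S)+\frac{\alpha p}2\sum_{T\in\T(e)}Y_t(S\sd T).
\]
Now average the two outcomes. The coefficient of $Y_t(S)$ is $(1-p)(1+p/2)+p\alpha/2\le1$. The coefficient of each other term is at most $\alpha p$.
\end{proof}

We absorb the error terms by assigning a small weight to every set that is still unexposed. Let
\[
H_t(S)=\E_x\Big[x_S\prod_{e\text{ not exposed by step }t}\Big(1+\alpha p\sum_{T\in\T(e)}x_T\Big)\Big]\ge0 .
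\]
If step $t+1$ exposes $e$, then $H_{t+1}$ is known before the outcome, and
\[
H_t(S)=H_{t+1}(S)+\alpha p\sum_{T\in\T(e)}H_{t+1}(S\sd T).
\]
Together with Claim \ref{clm:step}, this shows that $\sum_SH_t(S)Y_t(S)$ is a nonnegative supermartingale. It is at least $Y_t(\emptyset)$, and its initial value is $H_0(\emptyset)$.

Let $\bar x=\frac1n\sum_vx_v$. A set of size $j$ lies in at most $n^{r-j}$ sets of size $r$, and $\sum_{|T|=j}x_T\preceq(n\bar x)^j$. So for constants $C,C'$ depending only on $r$ and $d$,
\[
H_0(\emptyset)\le\E_x\exp\Big(C\alpha n\sum_{2\le j\le r,\ j\text{ even}}\bar x^{\,j}\Big)\le\E_x\exp(C'\alpha n\bar x^2).
\]
By \eqref{eq:subg} this is at most $2$ for a small enough constant $\alpha$. Optional stopping completes the proof. \qed

%=====================================================================
\subsection{From selections to paths: Proof of Lemma \ref{lem:K}}

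Define $K^{\rm e}(S)$ and $K^{\rm n}(S)$ like the final $K_t(S)$, but using only the exposed edges and only the exposed non-edges, respectively. Then $K=\sum_{S\subseteq V}K^{\rm e}(S)K^{\rm n}(S)$, where $V$ is the final discovered set.

\paragraph{Non-edges.}
Let $\beta\ge\delta$ be a small constant, and choose $U\supseteq V$ with $|U|=\beta n$. Put $\bar x_U=\frac1n\sum_{v\in U}x_v$. Every exposed set $e$ contains some $u\in U$, and the weights of non-edges are at most $\Lambda^{r+1}p$. We sum over $u$, $e$ and $T$, treating $u\in T$ and $u\notin T$ separately. This shows that the product defining $K^{\rm n}$ is $\preceq\Phi$, where
\[
\Phi=\exp\Big(Cn\sum_{2\le j\le r,\ j\text{ even}}\big(\bar x_U\,\bar x^{\,j-1}+\beta\,\bar x^{\,j}\big)\Big)
\]
and $C$ depends only on $r,d,\Lambda$. Pointwise, $\ln\Phi\le C'n(\beta^{1/2}\bar x^2+\beta^{-1/2}\bar x_U^2)$. The Cauchy--Schwarz inequality and \eqref{eq:subg} give $\E_x\Phi^2\le1+O(\sqrt\beta)$. Fix $\beta$ so small that $\|\Phi\|_2\le1+\varepsilon/2$.

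The function $\Phi$ is invariant under permutations of $U$. By Parseval's identity, for $S\subseteq U$ of size $2i$,
\begin{equation}\label{eq:nonedge}
K^{\rm n}(S)\le\widehat\Phi(S)\le\|\Phi\|_2\binom{\beta n}{2i}^{-1/2}\le(1+\varepsilon/2)\Big(\frac{2i}{\beta n}\Big)^i .
\end{equation}

\paragraph{Edges.}
A selection counted in $K^{\rm e}(S)$ is a subgraph $J$ of the incidence graph whose nodes of odd degree are exactly the vertices of $S$. It decomposes into $|S|/2$ explored paths and some explored cycles, with no incidence used twice. Together they pass through a selected edge $e$ exactly $|T_e|/2$ times.

The part of $J$ that belongs to tree edges is a forest. Each leaf of this forest is a vertex that lies in $S$ or in $T_e$ for a selected collision $e$. A forest has no more nodes of degree at least $3$ than leaves. So the number of selected tree edges with $|T_e|\ge4$ is at most $|S|+\sum_{e\text{ collision}}|T_e|$.

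Put $C_1=\Lambda\theta^{-r}$ and $B=\Lambda C_1^2$. It follows that the contribution of $J$ is at most $C_1^{|S|}$ times the product of the weights of its paths and cycles. The paths and cycles determine $J$. Writing $W^\circ$ for the total weight of the explored cycles, we obtain
\[
\sum_{|S|=2i}K^{\rm e}(S)\le C_1^{2i}\,\frac{W^i}{i!}\,\exp(W^\circ).
\]
Combining this with \eqref{eq:nonedge} and $i^i\le3^ii!$ gives
\[
K\le(1+\varepsilon/2)\exp(W^\circ)\sum_{i\ge0}\Big(\frac{6C_1^2W}{\beta n}\Big)^i .
\]
So there is a constant $\sigma_1>0$ such that $W\le\sigma_1n$ and $W^\circ\le\sigma_1$ imply $K\le1+\varepsilon$.

\paragraph{Cycles.}
The last exposed edge $e$ of a cycle is a collision. The rest of the cycle is a previously explored path with both ends in $e$. So the conditional mean increase of $W^\circ$, when $e$ is exposed, is at most $pB$ times the weight of such paths. A pair of vertices lies in at most $n^{r-2}$ sets of size $r$. Hence the sum of these conditional means is at most $C_2W/n$, where $C_2=(r-1)!\,dB$.

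Stop just before this predictable sum would exceed $C_2\sigma$, and apply Markov's inequality. This gives
\[
\Qq[W^\circ>\sigma_1]\le C_2\sigma/\sigma_1+\Qq[W>\sigma n].
\]
The lemma follows with $\sigma=\min\{\beta,\sigma_1,\varepsilon\sigma_1/C_2\}$. \qed

%=====================================================================
\subsection{Counting explored paths: Proof of Lemma \ref{lem:paths}}

All probabilities in this subsection refer to $\Qq$. We first show that the algorithm cannot arrange for many collisions on one path.

\begin{claim}\label{clm:hits}
There is $C_0=C_0(r,d)$ such that, for all $\ell\ge1$ and $j\ge0$, the expected number of explored paths of length $\ell$ with at least $j$ collisions is at most $nC_0^\ell(2\delta)^{j+1}$.
\end{claim}

\begin{proof}
Take $(r-1)\ell+1$ \emph{slots}, arranged in a chain of $\ell$ \emph{blocks} of size $r$, with consecutive blocks sharing one slot. Call a labeling $y$ of the slots by vertices \emph{valid} if the blocks receive $\ell$ distinct $r$-sets $e_1,\dots,e_\ell$. Every path is encoded by a valid labeling, and different paths have different encodings.

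Let $y$ be uniformly random, and let $G_0\sim\Qq$ be independent of it. Give the blocks their own independent stamps, and run the exploration on $G_0$ together with the blocks. For valid $y$, and conditioned on no $e_i$ lying in $G_0$, this is the original exploration conditioned on all $e_i$ being edges. Therefore the expectation in the claim is at most
\begin{equation}\label{eq:plant}
n^{(r-1)\ell+1}\Big(\frac p{1-p}\Big)^\ell\,\Pr[\mathcal E].
\end{equation}
Here $\mathcal E$ is the event that $y$ is valid, no $e_i$ lies in $G_0$, all blocks are exposed, and at least $j$ of them are collisions.

Reveal $G_0$ and the stamps at the start, but keep the labels hidden. Add vertices to $V$ one at a time. Whenever a vertex is added, reveal the hidden slots that carry it as a label, and call these slots \emph{hit}. When a block is to be exposed, \emph{open} its hidden slots one at a time: reveal the label and add it to $V$.

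This information suffices to run the exploration. Indeed, when $u$ is queried we know all slots labeled $u$, and hence the stamps of all edges at $u$. If we see a repeated label in a block or a repeated edge, we stop, since $\mathcal E$ has failed. At every moment the hidden labels are independent and uniform on $[n]\setminus V$. So each addition hits each hidden slot independently, with probability at most $2/n$. There are at most $\delta n$ additions. Summing over the possible times, any given $j+1$ slots are all hit with probability at most $(2\delta)^{j+1}$.

An exposed block opens at most $r-1$ slots, and at most $r-2$ if it is a collision. On $\mathcal E$ every slot is opened or hit, so at least $j+1$ slots are hit. Hence $\Pr[\mathcal E]\le2^{r\ell}(2\delta)^{j+1}$, and \eqref{eq:plant} proves the claim.
\end{proof}

Next we describe the shape of an oriented explored path. A step along a tree edge is \emph{up} if it goes from a child to the parent. It is \emph{down} if it goes from the parent to a child, and \emph{sideways} if it goes between two children. Each vertex is a child in at most one tree edge. So a tree step that follows a down or sideways step must be a down step.

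A path with $j$ collisions thus splits into $j+1$ possibly empty \emph{runs} of tree steps. Run $i$, for $0\le i\le j$, consists of $a_i$ up steps, at most one sideways step, and $b_i$ down steps. We call these data the \emph{pattern} of the path. An up step is determined by its starting vertex, and a sideways step has fewer than $r$ choices. A sequence of $b$ down steps from $w$ has $D_b(w)$ choices, where $D_b(w)$ is the number of descendants of $w$ at depth $b$.

For $\gamma>\max\{k,1\}$ and $U\subseteq[n]$, let $E_i(U)$ be the number of edges of the whole hypergraph that contain a vertex within distance $i$ of $U$. Put
\[
\mathcal R(U)=\sum_{i\ge0}\gamma^{-i}E_i(U).
\]
Distinct vertices have disjoint sets of descendants at any given depth. Hence
\begin{equation}\label{eq:R}
\sum_{b\ge1}\sum_{w\in U}\gamma^{-b}D_b(w)\le r\,\mathcal R(U),\qquad\sum_{v\in U}\deg(v)\le r\,\mathcal R(U).
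\end{equation}

\subsubsection{The linear regime: part (a)}

Choose $\gamma>\max\{k,1\}$ with $\gamma\theta^2<1$. Call a path of length $\ell$ \emph{tame} if $\mathcal R(e_1\cup\dots\cup e_\ell)\le A\ell$. We choose the constants in the order $A$, $\eta$, $\delta$, and treat three classes of paths. Every path of length $\ell$ has weight at most $B^\ell$.

\emph{Paths that are not tame.}
Sum over valid labelings, and apply Lemma \ref{lem:growth} and Markov's inequality. The expected number of such paths of length $\ell$ in the whole hypergraph is at most $nC^\ell e^{-cA\ell}$, where $c$ and $C$ do not depend on $A$. By Claim \ref{clm:hits} with $j=0$, the expected number of explored paths of length $\ell$ is at most $2\delta nC_0^\ell$. The expected number of paths with both properties is at most the geometric mean of these two bounds. For large $A$, their total expected weight is therefore $O(\sqrt\delta\,n)$.

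\emph{Tame paths with $j\le\eta\ell$ collisions.}
Reversal exchanges up and down steps, so we may orient each path to have at most $\ell/2$ down steps. For such a path $P$, let $g(P)$ be the product of the following factors:
\begin{itemize}
\item $r$ for each sideways step;
\item $r\deg(v)$ for each collision step that starts at $v$;
\item $D_b(w)$ for each maximal sequence of $b\ge1$ down steps that starts at $w$.
\end{itemize}
Fix a pattern. Choose a uniform starting vertex in $V$, and then make uniform choices according to the pattern. This generates $P$ with probability at least $1/(Ng(P))$. Hence $\sum_P1/g(P)\le N$, where the sum is over the paths with this pattern.

The product $g(P)$ involves $m\le2j+1$ numbers of the form $\deg(v)$ or $\gamma^{-b}D_b(w)$. By \eqref{eq:R} and tameness, their sum is at most $2rA\ell$. By the inequality of arithmetic and geometric means, and since $(z/m)^m\le e^z$, their product is at most $(2rA/\eta)^me^{\eta\ell}$. Therefore
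\[
g(P)\le\gamma^{\ell/2}e^{\eta\ell}\,(2r^2A/\eta)^{2j+1}.
\]
For $\eta\le1$, the number of patterns with given $\ell$ and $j$ is at most
\[
e^{\eta\ell}\Big(2\sum_{a,b\ge0}e^{-\eta(a+b)}\Big)^{j+1}\le e^{\eta\ell}(8/\eta^2)^{j+1}.
\]
So the tame paths with given $\ell$ and $j$ have total weight at most
\[
N\big(\theta\sqrt\gamma\,e^{2\eta}\big)^\ell\,(C_3/\eta^4)^{j+1},
\]
where $C_3\ge1$ depends only on $r,A,B,\theta$. Choose $\eta$ so small that $\theta\sqrt\gamma\,e^{2\eta}(C_3/\eta^4)^\eta<1$. Summing over $j\le\eta\ell$ and over $\ell$ gives $O(N)=O(\delta n)$.

\emph{Paths with more than $\eta\ell$ collisions.}
By Claim \ref{clm:hits}, their expected weight is at most $\sum_\ell n(BC_0)^\ell(2\delta)^{\eta\ell+1}$. This is $O(\delta n)$ for small $\delta$, which completes part (a).

\subsubsection{The polynomial regime: part (b)}

Now $r=2$, so there are no sideways steps, and $\delta=n^{a-1}$. Choose $\theta_1\in(\theta,1)$ and $\gamma>d$ with $2a\log_\gamma(\gamma\theta_1)<1$. By Lemma \ref{lem:growth} and \eqref{eq:R}, with probability $1-o(1)$ we have, for all $w$ and $b$,
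\[
D_b(w)\le\bar D_b:=\min\{N,\,C\gamma^b\ln n\}.
\]

Consider the collisions that contain a depth-$b$ descendant of $w$. Both ends of a collision are discovered before it is exposed, so their ancestors are already known at that time. At most $ND_b(w)$ exposures can produce such a collision, and each does so with conditional probability $p$. The exponential of the number of successes minus $2p$ times the number of attempts is a supermartingale. Thus, with probability $1-o(1)$, there are at most $2pND_b(w)+3\ln n$ such collisions, for all $w$ and all $b\le n$. In that case the number of ways to take $b$ down steps from $w$, followed by a collision, is at most
\[
\bar c_b:=4pN\bar D_b+6\ln n .
\]

Count the paths with a given pattern from each of their two ends. Their number is at most $N\bar c_{b_0}\cdots\bar c_{b_{j-1}}\bar D_{b_j}$ and at most $N\bar c_{a_j}\cdots\bar c_{a_1}\bar D_{a_0}$. It is therefore at most the geometric mean of these bounds.

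Let $\Psi=\sum_b\theta_1^b\bar D_b^{1/2}$. Since $\theta_1\sqrt\gamma>1>\theta_1$, the terms with $b$ near $\log_\gamma N$ dominate, and
\[
N\Psi^2=O(\ln n)\cdot N^{2\log_\gamma(\gamma\theta_1)}\le n^{1-\Omega(1)} .
\]
Consequently $\sum_b\theta_1^b\,\bar c_b^{1/2}\le2\sqrt{pN}\,\Psi+O(\sqrt{\ln n})=O(\sqrt{\ln n})$. Summing over patterns gives
\begin{equation}\label{eq:poly}
\sum_{P\text{ with $j$ collisions}}\theta_1^{\,\ell(P)-j}\le N\Psi^2\,(C_4\ln n)^j ,
\end{equation}
where $\ell(P)$ is the length of $P$ and $C_4\ge1$ is a constant.

Let $J$ be a large constant. By Claim \ref{clm:hits}, the paths with $j>J\ell/\ln n$ have expected weight at most
\[
2\delta n\sum_{\ell\ge1}(BC_0)^\ell(2\delta)^{J\ell/\ln n}.
\]
This is $o(n)$, because $(2\delta)^{J/\ln n}\le e^{-J(1-a)/2}$.

For the remaining paths, $j\le J\ell/\ln n$. For large $n$ this implies
\[
\theta^{\ell-j}B^j=\theta_1^{\ell-j}\,(\theta/\theta_1)^\ell\,(B\theta_1/\theta)^j\le\theta_1^{\ell-j}\,(2C_4\ln n)^{-j},
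\]
since $(O(\ln n))^{J/\ln n}\to1$. By \eqref{eq:poly}, their total weight is at most $2N\Psi^2=o(n)$. \qed

%=====================================================================
\section{Conclusion}\label{sec:conclusion}

Counting collisions detects two planted communities with the optimal query exponent. It stops being sublinear at $d\lambda^4=1$, and at that point every other method does too. As a consequence, the Goemans--Williamson ratio for Max-Cut cannot be attained with $o(n)$ queries.

We have not determined the best ratio that sublinear-query algorithms can attain. The constant $0.87$ comes from one gadget and a first-moment bound, and we do not expect it to be optimal. At the critical point $d\lambda^4=1$ we prove only a bound of $n^{1-o(1)}$. It would also be interesting to know whether the same threshold holds for streaming algorithms with polylogarithmically many passes.

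%=====================================================================
%=====================================================================
\appendix
\begin{center}\Large\bf Appendix\end{center}

\section{Inequalities for the normalized moment}

Let $s\ge2$ be an integer. For $a\in\mathbb R$ and $b>0$ let $f(a,b)=a^{2s}/b^{s-1}$. Set $f(0,0)=0$, and $f(a,0)=\infty$ for $a\ne0$.

\begin{fact}\label{fact:f}
\begin{enumerate}
\item[(i)] If the \emph{shares} $\alpha_i>0$ satisfy $\sum_i\alpha_i\le1$, then $f(\sum_ia_i,\sum_ib_i)\le\sum_i\alpha_i^{-s}f(a_i,b_i)$.
\item[(ii)] If $\xi$ has mean zero and finite support, and $c>0$, then
\[
\E f\big(a+\xi a',\ b+c(\xi^2+\E\xi^2)b'\big)\le f(a,b)+2(2s)^s(2/c)^{s-1}\,\E\xi^2\cdot f(a',b').
\]
\end{enumerate}
\end{fact}

\begin{proof}
The function $g(y,b)=y^s/b^{s-1}$ on $[0,\infty)^2$ is the perspective of $y^s$. It is therefore convex and homogeneous of degree one, and hence subadditive. It is nondecreasing in $y$, so $f(a,b)=g(a^2,b)$ is convex. Part (i) follows from $(\sum_ia_i)^2\le\sum_ia_i^2/\alpha_i$ and subadditivity.

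For (ii), let $\xi'$ be an independent copy of $\xi$, and put $\zeta=\xi-\xi'$. By Jensen's inequality and $\zeta^2\le2(\xi^2+\xi'^2)$, the left-hand side is at most $\E f(a+\zeta a',\,b+\frac c2\zeta^2b')$. The variable $\zeta$ is symmetric. Also
\[
\tfrac12\big((a+z)^{2s}+(a-z)^{2s}\big)\le(a^2+2sz^2)^s,
\]
because $\binom{2s}{2i}\le(2s)^i\binom si$. So the left-hand side is at most
\[
\E g\big(a^2+2s\zeta^2a'^2,\ b+\tfrac c2\zeta^2b'\big)\le f(a,b)+(2s)^s(2/c)^{s-1}\,\E\zeta^2\cdot f(a',b').
\]
Finally, $\E\zeta^2=2\E\xi^2$.
\end{proof}

\section{Growth of neighborhoods}

\begin{lemma}\label{lem:growth}
Let $\gamma>\max\{k,1\}$. There are $c,C>0$, depending only on $r,d,\gamma$, with the following property. Let $U\subseteq[n]$, and condition $\Qq$ on $\ell\ge0$ given $r$-subsets of $U$ being edges. Then
\[
\E\exp(c\,\mathcal R(U))\le\exp(C(|U|+\ell)).
\]
\end{lemma}

\begin{proof}
Run breadth-first search from $U$. Let $A_i$ be the size of layer $i$. Let $X_i$ be the number of new edges found from that layer, not counting the $\ell$ given edges. Then $A_0=|U|$, $A_{i+1}\le(r-1)X_i$, and
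\[
\mathcal R(U)=\frac\gamma{\gamma-1}\Big(\ell+\sum_i\gamma^{-i}X_i\Big).
\]
Given the earlier layers, $\E e^{zX_i}\le\exp(d(e^z-1)A_i)$ for $z\ge0$. Since $d(r-1)<\gamma$, we can choose a small $a>0$, and then a much smaller $t>0$, such that
\[
d\Big(\exp\big(\gamma^{-i}(t+a(r-1)/\gamma)\big)-1\Big)\le a\gamma^{-i}\qquad\text{for all }i\ge0 .
\]
Then $\exp\big(t\sum_{j<i}\gamma^{-j}X_j+a\gamma^{-i}A_i\big)$ is a supermartingale in $i$. Its initial value is $e^{a|U|}$, so the lemma holds with $c=t(\gamma-1)/\gamma$.
\end{proof}

\end{document}
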